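\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\w}{\omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\bG}{\mathbf G}
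\newcommand{\se}{\mathsf e}
\newcommand{\sg}{\mathsf g}
\newcommand{\sr}{\mathsf r}

\begin{document}

\title[The dichotomy with two frequencies]{The almost sure dichotomy for Schr\"odinger cocycles with two frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every analytic potential on the two-torus, almost every frequency and almost every energy, the Schr\"odinger cocycle either has a positive Lyapunov exponent or is analytically conjugate to a constant rotation. No smallness is assumed. This extends to two frequencies the global dichotomy of Avila--Krikorian and Avila--Fayad--Krikorian, and proves the Schr\"odinger Conjecture for these operators. In place of renormalization we use a quantitative Kotani theory and an average over the frequency.
\end{abstract}

\maketitle

\section{Introduction}

A frequency $\alpha\in\T^d=\R^d/\Z^d$ and a map $A:\T^d\to\SL(2,\R)$ define a quasiperiodic cocycle $(\alpha,A):(x,w)\mapsto(x+\alpha,A(x)w)$. We study the cocycles
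\[
A(x)=S_{v,E}(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix},
\]
with $v$ real analytic. They propagate the solutions of $Hu=Eu$, where
\begin{equation}\label{H}
(Hu)_l=u_{l+1}+u_{l-1}+v(x+l\alpha)u_l .
\end{equation}

Let $Z$ be the set of real energies at which the Lyapunov exponent vanishes. By Kotani's theory \cite{K,Si}, $Z$ is an essential support of the absolutely continuous spectrum, and for almost every $E\in Z$ the cocycle is conjugate to rotations by an $L^2$ map. The basic question is whether this measurable structure is in fact analytic.

For $d=1$ it is. Avila and Krikorian \cite{AK} proved that, for almost every $\alpha$ and almost every $E\in Z$, the cocycle is \emph{reducible}, that is, analytically conjugate to a constant. Avila, Fayad and Krikorian \cite{AFK} obtained an analytic conjugacy to rotations for every irrational $\alpha$. Both proofs rest on the convergence of renormalization, which is particular to the circle. We answer the question for $d=2$.

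\begin{thm}\label{main}
Let $v:\T^2\to\R$ be analytic. For almost every $\alpha\in\T^2$ and almost every $E\in\R$, either $(\alpha,S_{v,E})$ has a positive Lyapunov exponent, or there is an analytic $B:\T^2\to\SL(2,\R)$, homotopic to a constant, such that $B(x+\alpha)^{-1}S_{v,E}(x)B(x)$ is a constant rotation.
\end{thm}

Following \cite{A1}, call $E\in Z$ \emph{critical} if the exponent of $(\alpha,S_{v,E}(\cdot+iy))$ is positive for some arbitrarily small $y\in\R^2$.

\begin{cor}\label{cor}
Let $v:\T^2\to\R$ be analytic. For almost every $\alpha$:
\begin{enumerate}
\item For almost every $E\in Z$ and every $x$, the solutions of $Hu=Eu$ are spanned by two Bloch waves $e^{\pm2\pi il\rho}f_\pm(x+l\alpha)$ with $f_\pm$ analytic. In particular they are all bounded.
\item The critical energies have Lebesgue measure zero.
\item If $H$ has some absolutely continuous spectrum, this remains true for all potentials close enough to $v$ on a fixed complex neighborhood of $\T^2$.
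\end{enumerate}
\end{cor}

The boundedness in (1) is the Schr\"odinger Conjecture. It holds for analytic potentials with one frequency \cite{AFK}, and it is false for general ergodic potentials \cite{A2}.

Let us recall what else is known. In one frequency the dichotomy is now part of a detailed global theory \cite{A1,A3,A4,HY}; see \cite{AF} for finite smoothness. In several frequencies, reducibility comes from the theorems of Dinaburg--Sinai \cite{DS} and Eliasson \cite{E} and from their descendants, such as \cite{HWZ}. They require $v$ to be small in terms of $\alpha$, and an example of Bourgain \cite{B} shows that this dependence cannot be removed from Eliasson's theorem. Nonperturbative results, such as the localization theorem of Bourgain and Goldstein \cite{BG}, concern positive exponents. We know of no earlier reducibility theorem at arbitrary coupling with more than one frequency; see \cite{FK} and \cite[\S1.1]{HWZ} for discussions of this gap.

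Here is the idea of the proof. Let $1/K$ be the size of the complex displacements of $x$ that are not felt by the first $T$ iterates. A KAM scheme can be started at time $T$ if the cocycle is then close to rotations and $K^d\ll T$. Bounded iterates only give $K=O(T)$. For $d=1$ this is at the threshold, and renormalization supplies the missing $o(1)$. For $d=2$ a factor $\sqrt T$ is missing.

We conjugate the cocycle closer to rotations at each time $T=2^j$, with a relative error $\delta_j$. As in \cite{AFK}, the rotation angle is carried along without solving its cohomological equation. The $j$-th conjugacy adds to the angle a term of order $\delta_j^2$, and the derivatives of the Birkhoff sums of these terms are what makes $K$ grow. \emph{On average over $\alpha$} they grow like $\sqrt T$. This puts $d=2$ at the threshold. To cross it, we use that each term eventually behaves as a coboundary. The resulting gain must beat a loss $\exp(C\sum\delta_j)$, and it does so thanks to a form of Kotani's theory which is uniform in $x$ and controls $\sum\delta_j$.

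The averaging lemma (Lemma \ref{aver}) is a discrete relative of the velocity averaging lemma of \cite{GLPS}. The use of harmonic measure to exploit the reflectionless property is in the spirit of \cite{Re}. Proposition \ref{kotani}(1) is a counterpart, uniform in the phase, of a bound which for almost every phase goes back to \cite{DeS} (see also \cite{ALS}). The dyadic expansion in Lemma \ref{point} is of the kind used for rough paths \cite{L}.

\medskip
\noindent{\it Proof of Corollary \ref{cor}.}
Items (1) and (2) are immediate. For (3) we follow the proof of \cite[Theorem 1.1]{AFK}, with the notation of Section \ref{prelim}. Since $|Z|>0$, there are $M$ and a reducible energy $E_0\in Z$ such that $\alpha\in\DC(M)$, $\rho'(E_0)\ne0$, and $\rho(E_0)$ is a density point of $\DC_\alpha(M)$. By Lemma \ref{kam}, for $(v',E)$ near $(v,E_0)$ the cocycle is conjugate to a rotation whenever its rotation number lies in $\DC_\alpha(M)$. For fixed $v'$, the rotation numbers so obtained form a set of positive measure. Since $\rho$ has finite Dini derivatives at the corresponding energies, these have positive measure too. \qed

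\subsection{Further remarks}

\subsubsection{The set of frequencies}
As in \cite{BG}, our exceptional set of frequencies depends on $v$, and we do not describe it arithmetically.

\begin{problem}
Does the conclusion of Theorem \ref{main} hold for every Diophantine $\alpha\in\T^2$?
\end{problem}

\subsubsection{More frequencies}
The proofs in Section \ref{apriori} and of Lemma \ref{aver} do not use that $d=2$. For $d\ge3$, however, $\sqrt T$ is far above the threshold $T^{1/d}$, and our argument does not decide the question.

\section{Notations and preliminaries}\label{prelim}

We write $\w=(x,\alpha)\in\T^2\times\T^2$, $\w_l=(x+l\alpha,\alpha)$ and $A(\w)=S_{v,E}(x)$. The iterates $A_l(\w)$, $l\in\Z$, send $(u_0,u_{-1})$ to $(u_l,u_{l-1})$. We set $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, $R_\phi=e^{\phi J}$ and $T_j=2^j$. The norm $\|\cdot\|_h$ is the supremum over $|\Im x_1|,|\Im x_2|<h$, and $P_z(t)=\Im z/(\pi|t-z|^2)$ is the Poisson kernel. We call $\alpha$ \emph{nonresonant} if $1,\alpha_1,\alpha_2$ are rationally independent.

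\subsection{The fibered rotation number}
Let $\alpha$ be nonresonant. The fibered rotation number $\rho\in\R/\Z$ of a cocycle homotopic to a constant \cite{H} is invariant under conjugacies homotopic to a constant. It satisfies $\|\rho-\phi/2\pi\|_\T\le C\|A-R_\phi\|_{C^0}$ for constant $\phi$. By Deift and Simon \cite{DeS}, $E\mapsto\rho(\alpha,S_{v,E})$ has a nonzero derivative at almost every point of $Z$. So the preimage in $Z$ of a null set is null.

\subsection{Arithmetic conditions}
Let $\psi(t)=t^2\log^2(2+t)$. We write $\alpha\in\DC(M)$ if $\|\nu\cdot\alpha\|_\T\ge1/(M\psi(|\nu|))$ for all $\nu\in\Z^2\smallsetminus\{0\}$, and if for every square $V\subset\T^2$ and every $N\ge2$
\begin{equation}\label{disc}
\big|\#\{0\le l<N:\ l\alpha\in V\}-N|V|\big|\le M\log^4N .
\end{equation}
We write $\rho\in\DC_\alpha(M)$ if $\|2\rho-\nu\cdot\alpha\|_\T\ge1/(M\psi(1+|\nu|))$ for all $\nu$. In both cases the union over $M$ has full measure, by Borel--Cantelli and, for \eqref{disc}, by a theorem of Schmidt \cite{Sc}.

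The next two lemmas are classical \cite{Ru,DS}. We include proofs because we need the sharp exponent.

\begin{lem}\label{coh}
Let $\alpha\in\DC(M)$ and $0<h'<h\le1$. Suppose that $\beta=0$ and $g$ has mean zero, or that $\beta=\pm2\rho$ with $\rho\in\DC_\alpha(M)$. Then $e^{2\pi i\beta}u(x+\alpha)-u(x)=g(x)$ has a solution with $\|u\|_{h-h'}\le C(M)\psi(1/h')\|g\|_h$.
\end{lem}

\begin{proof}
The relevant numbers $\nu\cdot\alpha+\beta$ with $|\nu|\le t$ are at distance at least $c/\psi(t)$ from each other and from $0$. Hence $\sum_{|\nu|\le t}\|\nu\cdot\alpha+\beta\|_\T^{-2}\le C\psi(t)^2$. Also $\sum|\hat g(\nu)|^2e^{4\pi h(|\nu_1|+|\nu_2|)}\le4\|g\|_h^2$. Apply the Cauchy--Schwarz inequality to the Fourier series of $u$.
\end{proof}

\begin{lem}\label{kam}
Let $\alpha\in\DC(M)$ and $h\le1$. Let $A:\T^2\to\SL(2,\R)$ satisfy $\|A-R_\phi\|_h\le c(M)/\psi(1/h)$ for a constant $\phi\in\R$. If $\rho=\rho(\alpha,A)\in\DC_\alpha(M)$, then $(\alpha,A)$ is conjugate to $R=R_{2\pi\rho}$ by an analytic map close to the identity.
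\end{lem}

\begin{proof}
We have $A=Re^F$ with $\varepsilon=\|F\|_h\le C\|A-R_\phi\|_h$. Let $tJ$ be the mean of the antisymmetric part of $F$. Solve $R^{-1}Y(x+\alpha)R-Y(x)=F(x)-tJ$ by Lemma \ref{coh}. On the strip of width $h-h'$,
\[
e^{-Y(x+\alpha)}A(x)e^{Y(x)}=Re^{-(Y+F-tJ)}e^Fe^Y=Re^{tJ}\big(1+O(\psi(1/h')\varepsilon^2)\big).
\]
The rotation number is unchanged, so also $t=O(\psi(1/h')\varepsilon^2)$. The iteration of this step, with $h'=h/4,h/8,\dots$, converges.
\end{proof}

\subsection{Weyl functions}
Let $\alpha$ be nonresonant and $z=t+iy$ with $y>0$. Let $u^\pm$ be the solutions of $Hu=zu$ which are $\ell^2$ at $\pm\infty$. The functions $m_\pm=-u^\pm_{\pm1}/u^\pm_0$ are Herglotz. The slopes $\mu_\pm=u^\pm_{-1}/u^\pm_0$ and the diagonal Green function at $0$ are
\[
\mu_+=z-v(x)+m_+,\qquad \mu_-=-m_-,\qquad G(z,\w)=\frac1{\mu_--\mu_+}.
\]
The Lyapunov exponent $L(z)$ is the logarithmic potential of the density of states, and is positive and harmonic for $y>0$. We use two facts from Kotani's theory \cite{K,Si}. First,
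\begin{equation}\label{ident}
\int\log\Big(1+\frac y{\Im m_\pm}\Big)dx=2L(z),\qquad \int\Im G\,dx=\partial_yL(z).
\end{equation}
Second, for almost every $x$ the operator is \emph{reflectionless}: $\mu_+(E+i0)=\overline{\mu_-(E+i0)}$ for almost every $E\in Z$.

\subsection{Conformal structures}\label{conf}
Fix a real $E$. For an interval $I\subset\Z$ and for $j\ge1$ let
\[
N_l=A_l^{-1}\begin{pmatrix}0&0\\1&0\end{pmatrix}A_l,\qquad Q_I=\sum_{l\in I}N_l,\qquad Q_j=\sum_{|l|<T_j}\Big(1-\frac{|l|}{T_j}\Big)N_l .
\]
We have $N_l=Jq_l$, where $q_l$ is the quadratic form $(u_0,u_{-1})\mapsto u_l^2$. Since $\det(q_l+q_{l+1})=1$ and $\sqrt{\det}$ is superadditive on nonnegative forms, $\det Q_j\ge cT_j^2$. Let $J_j=Q_j/\sqrt{\det Q_j}$. Then $J_j(\w)=BJB^{-1}$ for some $B\in\SL(2,\R)$, called a \emph{frame} of $J_j(\w)$. It defines a norm on matrices, $|X|_{j,\w}=\|B^{-1}XB\|$. Finally let $J_{j,a}(\w)=A_a(\w)^{-1}J_j(\w_a)A_a(\w)$. This is given by the same formula as $J_j$, with the weights centered at $a$.

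\begin{defn}
The point $\w$ is \emph{$(j,\delta)$-balanced with constant $C$} if for every interval $I\subset[-4T_j,4T_j]$
\[
|Q_I|_{j,\w}\le CT_j,\qquad |[Q_I,J_j]|_{j,\w}\le C\delta T_j .
\]
\end{defn}

Thus each $Q_I$ is $O(\delta T_j)$-close to a multiple of $J_j$. The sums defining $J_{j,a}$ and $J_{j+1,a}$ are averages of such $Q_I$, and the increment in $a$ of the first one has the form $(Q_I-Q_{I'})/T_j$. So for small $\delta$ and $|a|\le2T_j$ we have, in the norm $|\cdot|_{j,\w}$,
\begin{equation}\label{slow}
J_{j,a+1}-J_{j,a}=O(\delta/T_j),\qquad J_{j,a}=J_j(\w)+O(\delta),\qquad J_{j+1,a}=J_j(\w)+O(\delta).
\end{equation}
The same reasoning gives the following \emph{stability property}. Suppose that at a possibly complex point $\w'$ all these $Q_I$ have moved by at most $\delta'T_j$, with $\delta'$ small. Then the matrices $J_{j,a}(\w')$ and $J_{j+1,a}(\w')$ are defined and satisfy \eqref{slow} with $\delta+\delta'$ in place of $\delta$. If $\w'$ is real, it is $(j,\delta+\delta')$-balanced, with a constant depending only on $C$.

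\section{A priori bounds}\label{apriori}

In this section $\alpha$ is nonresonant. Only Proposition \ref{kotani} and the definitions before it are used later.

Let $\gamma$ be a small power of $2$ and let $n$ be a large integer. Put
\[
\ell=20n,\qquad k_1=5n\ell=100n^2 .
\]

\begin{defn}
Cover $\{0,\dots,k_1\}$ by at most $\gamma n$ consecutive intervals, called steps. Their lengths must be at least $1/\gamma$, the first must start at $0$ and have length $1/\gamma$, and consecutive lengths must have ratio $\frac12$, $1$ or $2$. Let $1/\delta_j$ be the length of the step containing $j$. A sequence $(\delta_j)_{0\le j\le k_1}$ obtained in this way is a \emph{profile}.
\end{defn}

There are at most $3^{\gamma n}$ profiles. With $\sigma(i,j)=\sum_{i\le r<j}\delta_r$ for $i\le j$, every profile satisfies
\begin{equation}\label{prof1}
\frac1{j+1/\gamma}\le\delta_j\le\gamma,\qquad \sum_j\delta_j\le\gamma n,\qquad (\delta_i/\delta_j)^{\pm1}\le2e^{\sigma(i,j)} .
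\end{equation}
Comparison with an integral then gives
\begin{equation}\label{prof2}
\sum_{i<j}e^{-\lambda\sigma(i,j)}\le\frac4{\lambda\delta_j},\qquad\lambda\ge2 .
\end{equation}

Let $Z_M$ be the set of $E\in Z$ such that
\begin{equation}\label{dos}
\sum_{0\le l<T}\Im G(E+i/T,\w_l)\le MT\qquad\text{for all $x\in\T^2$ and all integers $T\ge1$.}
\end{equation}
Given $M$ and $k_0$, we say that $(E,\alpha)$ \emph{follows} a profile if for each $k_0\le j\le k_1$ there is an $x$ such that all the points $\w_l$, $0\le l<2^{2\ell}T_j$, are $(j,\delta_j)$-balanced with constant $C_0$. Here $C_0=C_0(M)$ is given by the proof below.

\begin{prop}\label{kotani}
\begin{enumerate}
\item Almost every $E\in Z$ belongs to some $Z_M$.
\item Let $\gamma$ be small depending on $M$. Let $Z_M(k_0,n)$ be the set of $E\in Z_M$ such that $(E,\alpha)$ follows some profile. Then
\[
\lim_{k_0\to\infty}\limsup_{n\to\infty}|Z_M\smallsetminus Z_M(k_0,n)|=0 .
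\]
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition \ref{kotani}(1)}
Fix a small absolute constant $\kappa$. By the density theorem it is enough to treat almost every point of a compact set $F\subset Z$ for which there is $r_0<1$ such that $|[E-r,E+r]\smallsetminus Z|\le\kappa r$ for all $E\in F$ and $r\le r_0$. Let $d(t)=\dist(t,F)$, $t^*=t+id(t)$, and
\[
\Gamma=\{t+iy:\ y>0,\ d(t)\le y\le1\},\qquad X=\{t\notin Z:\ d(t)<r_0/10\}.
\]
Cut $\R\smallsetminus F$ into intervals $W$ with $|W|\le\dist(W,F)\le4|W|$. Then $|W\cap X|\le C\kappa|W|$. For $z\in\Gamma$ we have $|z-t|\ge d(t)/2$, so $P_z$ is comparable to a constant on each $W$. Hence the operator
\[
\cP\varphi(z)=\int_XP_z(t)\varphi(t^*)\,dt
\]
satisfies $\cP1\le C\kappa\le\frac12$ on $\Gamma$.

\emph{A barrier.} We argue as for the Marcinkiewicz integral. Let $\|\varphi\|=\int_X|\varphi(t^*)|\,dt/d(t)$. For $t,s\in X$ the distances $|t-s^*|$ and $|s-t^*|$ are comparable. Therefore $\int_X|t-s^*|^{-2}ds\le C\kappa/d(t)$, and $\|\cP\varphi\|\le\frac12\|\varphi\|$. It follows that $g=\sum_{m\ge0}\cP^m(\Im)$ is a positive harmonic function with $\|g\|<\infty$. For $E\in F$ and $\eta>0$,
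\begin{equation}\label{barrier}
\frac{g(E+i\eta)}\eta\le1+\int_X\frac{g(t^*)}{(t-E)^2}\,dt .
\end{equation}
The integral of the right side over $F$ is at most $|F|+2\|g\|$. So it is finite for almost every $E\in F$.

\emph{Comparison.} By continuity it suffices to prove \eqref{dos} for the phases $x$ which are reflectionless along their orbit. Let $H'$ be the restriction of $H$ to $[1,T-1]$ and $\Delta(z)=\det(z-H')$. Solving the recursion gives $u_0^+/u_T^+=\Delta f_1$, where $f_1$ is the sum of $m_+(\w_T)$ and $\det(z-H|_{[1,T]})/\Delta$. Thus $f_1$ is Herglotz. Likewise $u_T^-/u_0^-=\Delta f_2$ with $f_2$ Herglotz. Put $f=\log|f_1f_2|$ and
\[
\Phi=\log\Big|\frac{u_0^+u_T^-}{u_T^+u_0^-}\Big|=2\log|\Delta|+f .
\]
The function $\Phi$ is the Poisson integral of its boundary values, which vanish almost everywhere on $Z$. Since the harmonic conjugate of $f$ is bounded, $\int P_z(t)|f(t)-f(z)|\,dt\le C$ and $|\nabla f(z)|\le C/\Im z$, with absolute constants. So $|f(t)-f(t^*)|$ has bounded mean on each $W$. For $z\in\Gamma$ this yields
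\begin{equation}\label{bmo}
\int_{\R\smallsetminus F}P_z(t)\big(|f(t)-f(t^*)|+|f(t^*)-f(z)|\big)\,dt\le C .
\end{equation}
The zeros of $\Delta$ are real, so $\Phi(t)\le\Phi(t^*)+|f(t)-f(t^*)|$. Where $d(t)\ge r_0/10$ we use the trivial bound $\Phi(t^*)\le C_FT\log(2+|t|)$, with $C_F$ independent of $x$ and $T$. We obtain, on $\Gamma$,
\[
\Phi\le C+C_FT\,\Im+\cP\Phi .
\]
By \eqref{bmo}, $\cP|f|\le\frac12|f|+C$, whence $\cP^m|f|\to0$. Also $\log|\Delta|$ is bounded above on $\Gamma$. Iterating the last inequality therefore gives $\Phi\le2C+C_FTg$ on $\Gamma$.

\emph{Conclusion.} Let $E\in F$ and $\eta=1/T\le r_0$; smaller $T$ are trivial. We can choose $t\in Z$ with $|t-E|\le\eta$, $\Phi(t)=0$ and $|f(t)-f(t+i\eta)|\le C$. Using $\log(1+s)\ge s/(1+s)$ for each eigenvalue of $H'$,
\[
\eta\Im\tr(H'-t-i\eta)^{-1}\le2\log\frac{|\Delta(t+i\eta)|}{|\Delta(t)|}\le C+C_FTg(t+i\eta).
\]
By Harnack's inequality we may replace $t$ by $E$ on both ends, up to a constant. The right side is then bounded by \eqref{barrier}. Decoupling $[1,T-1]$ is a perturbation of rank at most $4$, so the sum in \eqref{dos} differs from $\Im\tr(H'-E-i\eta)^{-1}$ by $O(1/\eta)$. \qed

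\subsection{The reflection angle}
Consider the symmetric matrix
\[
\bG(z,\w)=\frac1{\mu_--\mu_+}\begin{pmatrix}1&(\mu_++\mu_-)/2\\(\mu_++\mu_-)/2&\mu_+\mu_-\end{pmatrix}.
\]
It has determinant $-\frac14$, and $\bG(z,\w_1)=S_{v,z}(x)\bG(z,\w)S_{v,z}(x)^T$. For real $w\ne0$ the function $w^T\bG w=(w_1+w_2\mu_+)(w_1+w_2\mu_-)/(\mu_--\mu_+)$ is Herglotz. Define
\[
\epsilon(z,\w)=\sup_{w\ne0}\Big|\arg(w^T\bG w)-\frac\pi2\Big|,\qquad\bar\epsilon(z)=\int\epsilon(z,\w)\,dx .
\]
The function $\epsilon$ is bounded and subharmonic in $z$. Diagonalizing the real and imaginary parts together, we find a real unimodular basis in which
\begin{equation}\label{normal}
\bG=\tfrac i2\operatorname{diag}(e^{-i\epsilon},e^{i\epsilon}).
\end{equation}
In this basis one checks the M\"obius invariant formula $\sin\epsilon=|\mu_+-\bar\mu_-|/|\mu_+-\mu_-|$.

\begin{lem}\label{angle}
\begin{enumerate}
\item For $l\ge0$, $\ \epsilon(z,\w_l)\le2\epsilon(z,\w)+C\Im z\sum_{0\le r<l}\Im G(z,\w_r)$.
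\item Let $E\in Z_M$ and let $\delta$ be small depending on $M$. If $\epsilon(E+i/T_j,\w_l)\le\delta$ for $|l|\le4T_j+1$, then $\w$ is $(j,\delta)$-balanced, with a constant depending only on $M$.
\item Let $\cD=L/y-\partial_yL$. Then $\cD\ge0$. For $y\le1$ and every subset $X$ of a fixed bounded interval,
\[
\int_X\bar\epsilon(t+iy)\,dt\le C\Big(\int_X\cD(t+iy)\,dt\Big)^{1/2}+C\sqrt y .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $z=E+i\eta$ and $\bG_l=A_l^{-1}\bG(z,\w_l)(A_l^{-1})^T$, with $A_l$ taken at the real energy $E$. Then
\begin{equation}\label{step}
\bG_{l+1}=(1-i\eta N_l)\,\bG_l\,(1-i\eta N_l)^T,\qquad\tr(q_l\bG_l)=G(z,\w_l).
\end{equation}
Suppose $\epsilon(z,\w_l)\le\pi/3$. In the basis \eqref{normal} for $\bG_l$ we have $\|N_l\|\le4\Im G(z,\w_l)\le4/\eta$. Hence $\min(\epsilon,\pi/3)$ increases by at most $C\eta\Im G(z,\w_l)$ in one step, which proves (1).

For (2), write $\bG_l=X_l+iY_l$. In the same basis, \eqref{step} gives
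\begin{equation}\label{real}
X_{l+1}-X_l=\tfrac\eta2(N_l+N_l^T)+O(\delta\eta\|N_l\|).
\end{equation}
Both $X_l$ and $X_{l+1}$ are $O(\delta)$, and $\|N_l+N_l^T\|=\|N_l\|$. So $\eta\|N_l\|=O(\delta)$, and then $Y_{l+1}-Y_l=O(\delta\eta\|N_l\|)$. By \eqref{dos}, the positive forms $Y_l$, $|l|\le4T_j+1$, agree up to a factor $1+O(\delta)$. Thus all these estimates hold in the single basis attached to $\bG_0$. There $\|Q_I\|=O(T_j)$, and summing \eqref{real} gives $Q_I+Q_I^T=O(\delta T_j)$. Since $\det Q_j\ge cT_j^2$, it follows that $J_j=J+O(\delta)$ in this basis, and (2) is proved.

Item (3) is Kotani's inequality. Let $n_\pm=\Im m_\pm+y/2$ and $r=|\mu_+-\bar\mu_--iy|/|\mu_+-\mu_-|$. Then $\sin\epsilon\le r+y|G|$ and
\[
(n_+^{-1}+n_-^{-1})\,r^2=n_+^{-1}+n_-^{-1}-4\Im G .
\]
By \eqref{ident} and $\log(1+s)\ge s/(1+s/2)$, the integral of this in $x$ is at most $4\cD$. Conclude by Cauchy--Schwarz, using $\int_Xn_+\,dt\le C$ and $\int|G|^2dt\le\pi/y$.
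\end{proof}

\subsection{Proof of Proposition \ref{kotani}(2)}
Since $\partial_yL$ is a Poisson integral, $L(E+iy)=O(y)$ for almost every $E\in Z$. So we may restrict to a compact set $F\subset Z_M$ on which this holds uniformly. Let again $d=\dist(\cdot,F)$. We have $\cD=-y\,\partial_y(L/y)$, so Harnack's inequality gives
\[
\iint_{d(t)\le y\le1}\cD(t+iy)\,dt\,\frac{dy}y<\infty .
\]
Hence for $0\le p\le5n$ we can choose $y_p\in(2^{-(p+5)\ell},2^{-(p+4)\ell})$ so that
\[
\sum_p\int_{d\le y_p}\cD(t+iy_p)\,dt=o(1/n)\qquad\text{as }n\to\infty .
\]
Put $i_p=\max((p-1)\ell,\lfloor k_0/2\rfloor)$, and let $f_p(t)$ be $\bar\epsilon(t+iy_p)$ if $d(t)\le2^{-i_p}$ and $0$ otherwise. Each $t$ satisfies $y_p<d(t)\le2^{-i_p}$ for at most $7$ values of $p$. By Lemma \ref{angle}(3) and Cauchy--Schwarz,
\[
\varpi:=\sum_p\|f_p\|_{L^1}\le C\,|\{0<d\le2^{1-k_0/2}\}|+o(1).
\]
Thus $\varpi\to0$ when $n\to\infty$ and then $k_0\to\infty$.

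Take two dyadic grids on $\R$ such that every interval of length $2^{1-i}$ lies in an interval of length $2^{3-i}$ of one of them. For either grid, the averages $f_{p,i}$ of $f_p$ on the intervals of length $2^{3-i}$ form a martingale in $i$. Let $\beta_i(E)$ be the largest $f_{p,i}(E)$, over both grids and all $p$ with $i_p\le i<(p+1)\ell$; it is $0$ if there is no such $p$.

\emph{Outside a set of energies of measure $O_\gamma(\varpi)$, some profile satisfies $\delta_i\ge\beta_i$ for all $i$.} By the maximal inequality we may assume $\beta_i\le\gamma/2$ for all $i$. Let
\[
\lambda_j=\min\Big(\frac2\gamma+\frac j{10},\ \min_i\Big(\frac1{\beta_i}+\frac{|i-j|}{10}\Big)\Big).
\]
Construct the steps successively, the one starting at $j$ having as length the power of $2$ in $(\lambda_j/4,\lambda_j/2]$. Their lengths obey the rules, and $1/\lambda_j\le\delta_j\le5/\lambda_j$. Their number is at most $1+5\sum_j1/\lambda_j$, and it remains to bound this by $\gamma n$.

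Let $\xi\ge\gamma^2/n$ be a power of $2$. If the inner minimum is at most $1/\xi$, then $j$ is within $10/\xi$ of an index at which one of the martingales is at least $\xi$. Consider the maximal runs of indices on which $f_{p,i}\ge\xi/2$ and which reach $\xi$. By Doob's upcrossing inequality, the integral in $E$ of their number is at most $C\|f_p\|_{L^1}/\xi$. Their total length, multiplied by $\xi$ and summed over $\xi$, is at most $C\sum_if_{p,i}$, where $i$ takes at most $2\ell$ values. Therefore
\[
\sum_j\frac1{\lambda_j}\le C\log n+C\gamma^2n+Y(E),\qquad\text{with}\quad\int Y\,dE\le C\varpi\,(\ell+n/\gamma^2).
\]
Markov's inequality proves the claim.

\emph{If $E\in F$, then $(E,\alpha)$ follows this profile.} Let $j\ge k_0$, $p=\lfloor j/\ell\rfloor$ and $z=E+i/T_j$. For large $k_0$ and $n$, \eqref{prof1} gives
\[
\int P_z(t)\,\bar\epsilon(t+iy_p)\,dt\le C\sum_{i_p\le r\le j}2^{r-j}\beta_r+C2^{i_p-j}\le C\delta_j .
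\]
Choose $x$ with $\int P_z(t)\,\epsilon(t+iy_p,\w)\,dt\le C\delta_j$. Apply Lemma \ref{angle}(1) at $t+iy_p$ and integrate against $P_z$. By subharmonicity, Harnack's inequality and \eqref{dos}, for $0\le l\le2^{2\ell+1}T_j$ we get
\[
\epsilon(z,\w_l)\le C\delta_j+CMy_p2^{2\ell}T_j\le C\delta_j ,
\]
because $y_pT_j\le2^{-3\ell}$. Lemma \ref{angle}(2) completes the proof. \qed

\section{The inductive step}\label{induct}

From now on $M$ is fixed, and $C$, $c$ denote constants depending only on $M$. We choose, in this order, a large $\Lambda$, a much larger $\Lambda_1$, a small $\gamma$, an arbitrary $k_0\ge1$, and a large $n$. Constants $C_\Lambda$ may also depend on $\Lambda$. We fix a profile and an energy with $|E|\le2+\sup|v|$; the lower bound on $n$ will not depend on them. All levels $i,j,k$ lie in $[k_0,k_1]$.

\subsection{Statement}
Let $d_j(\w,\w')=\max(|x-x'|,T_j|\alpha-\alpha'|)$, with sup norms on $\C^2$, and let $D_j(\w,r)$ be the corresponding complex polydisc. Fix $h_0\le1/10$ such that $\|v\|_{10h_0}<\infty$.

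\begin{defn}\label{defK}
For real $\w$, let $1/K_j(\w)$ be the largest $r\le h_0$ such that
\[
|A_l(\w^1)^{-1}A_l(\w^2)-1|_{j,\w^0}\le1,\qquad|Q_I(\w^1)-Q_I(\w^2)|_{j,\w^0}\le\Lambda\delta_jT_j
\]
for all $\w^0,\w^1,\w^2\in D_j(\w,r)$ with $\w^0$ real, all $|l|\le4T_j$ and all intervals $I\subset[-4T_j,4T_j]$.
\end{defn}

The function $1/K_j$ is $1$-Lipschitz for $d_j$. By the Schwarz lemma, if $d_j(\w,\w^1)\le1/(2K_j)$ then both bounds improve by the factor $2K_jd_j(\w^1,\w^2)$. The function $K_{k_0}$ is bounded independently of $n$.

Let $C_1=C_1(M)$ be the constant, with respect to $\delta_j$, which the stability property produces from $C_0$ when $\delta=\delta_j$ and $\delta'=2\delta_j$. We call $\alpha\in\DC(M)$ \emph{$k$-good} if for all $x$ and all $j\le k$ the point $(x,\alpha)$ is $(j,\delta_j)$-balanced with constant $C_1$, and
\begin{equation}\label{sup}
K_j(x,\alpha)\le e^{n/2}T_j^{1/2}.
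\end{equation}

\begin{prop}\label{mean}
If $\cG$ is a compact set of $k$-good frequencies, then
\[
\int_\cG\int_{\T^2}K_k^2\,dx\,d\alpha\le T_k\,e^{2\sqrt\gamma\,n-k/\ell}.
\]
\end{prop}

The rest of the section proves this. The source of cancellation is the following lemma.

\begin{lem}\label{aver}
For every Lipschitz $\Theta:\T^2\times\T^2\to\R$ and all integers $T,N\ge1$,
\[
\int\Big|\sum_{0\le l<N}(\partial_x\Theta)(x+lT\alpha,\alpha)\Big|^2d\w\le CN\int\big(|\partial_x\Theta|^2+T^{-2}|\partial_\alpha\Theta|^2\big)\,d\w .
\]
\end{lem}

\begin{proof}
Let $\Theta_\nu(\alpha)$ be the Fourier coefficients in $x$, and let $F_N$ be the Fej\'er kernel, of mean one. The left side is at most
\[
CN\sum_\nu|\nu|^2\int|\Theta_\nu(\alpha)|^2F_N(T\nu\cdot\alpha)\,d\alpha .
\]
Suppose for instance that $|\nu|=|\nu_1|>0$. Cut the $\alpha_1$-circle into intervals of length $1/(T|\nu|)$. On each of them $F_N(T\nu\cdot\alpha)$ has mean one, and $|\Theta_\nu|^2$ exceeds its own mean by at most $2\int|\Theta_\nu||\partial_{\alpha_1}\Theta_\nu|$. So the integral above is at most $\|\Theta_\nu\|_2^2+2\|\Theta_\nu\|_2\|\partial_\alpha\Theta_\nu\|_2/(T|\nu|)$. Sum over $\nu$.
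\end{proof}

\subsection{The rotation angle}
If $J'$, $J''$ are nearby traceless matrices with square $-1$, then
\[
\Pi(J'',J')=\frac{1-J''J'}{\sqrt{\det(1-J''J')}}
\]
conjugates $J'$ to $J''$. The map $\Pi$ is holomorphic and commutes with conjugation. The matrices $BJB^{-1}$, $B\in\SL(2,\R)$, form a hyperbolic plane. There $\Pi$ is defined for all pairs, and it is the translation along the geodesic. The product of the $\Pi$ around a triangle with first vertex $J'$ is $e^{\theta J'}$, where $\pm2\theta$ is the oriented area. Near the diagonal, $\theta$ is holomorphic in the vertices and vanishes when two of them coincide. So it is bounded by a constant times the product of the lengths of any two sides.

Put
\[
\Pi_j=\Pi(J_{j+1},J_j),\qquad\Pi_j'=\Pi(J_{j,T_j},J_{j,T_j-1})\cdots\Pi(J_{j,1},J_{j,0}).
\]
Let $B_{k_0}$ be the positive symmetric frame of $J_{k_0}$, and let $B_{j+1}=\Pi_jB_j$. Then $B_j$ is a frame of $J_j$, homotopic to a constant. Both $A(\w)^{-1}B_j(\w_1)$ and $\Pi(J_{j,1},J_{j,0})B_j(\w)$ are frames of $J_{j,1}$. Hence
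\begin{equation}\label{one}
A(\w)=B_j(\w_1)\,R_{\phi_j(\w)}\,B_j(\w)^{-1}\,\Pi(J_{j,1},J_{j,0})^{-1}
\end{equation}
for a real analytic function $\phi_j:\T^2\times\T^2\to\R$. We can choose these functions so that $\theta_j=\phi_{j+1}-\phi_j$ is the angle $\theta$ of the quadrilateral $J_{j,0}$, $J_{j+1,0}$, $J_{j+1,1}$, $J_{j,1}$. Let
\[
\Psi_j(\w)=\sum_{0\le l<T_j}\phi_j(\w_l),\qquad\Theta_j(\w)=\sum_{0\le l<T_j}\theta_j(\w_l).
\]
Iterating \eqref{one} gives
\begin{equation}\label{fact}
A_{T_j}(\w)=B_j(\w_{T_j})\,R_{\Psi_j(\w)}\,B_j(\w)^{-1}\,\Pi_j'(\w)^{-1}.
\end{equation}
We separate the recent contributions to the angle from the old ones:
\begin{equation}\label{split}
\Psi_j(\w)=\Psi_j^{\rm old}(\w)+\sum_{j-\ell<i<j}\ \sum_{a\in T_i\Z\cap[0,T_j)}\Theta_i(\w_a).
\end{equation}
Here $\Psi_j^{\rm old}$ is the Birkhoff sum of length $T_j$ of $\phi_{k_0}+\sum_{i\le j-\ell}\theta_i$.

\subsection{Neighborhoods of $\cG$}
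Lemma \ref{aver} involves all frequencies, so we must cut off near $\cG$, at a scale which depends on $x$. Let
\begin{gather*}
b_k=e^{\gamma n}+e^{-3n}T_k^{1/2},\qquad\cT_k=\{(j,a):\ j\le k,\ a\in T_j\Z,\ |a|\le8(T_k-T_j)\},\\
K_k^*(\w)=\max\Big(b_k,\max_{(j,a)\in\cT_k}K_j(\w_a)\Big),\qquad t_k(\w)=\Lambda T_k\dist(\alpha,\cG)K_k^*(\w),
\end{gather*}
and let $U_k=\{t_k\le1\}$. We use the same definitions at all lower levels. The set $U_k$ contains $\T^2\times\cG$, and
\begin{equation}\label{nest}
t_j(\w_a)\le2^{j-k}t_k(\w)\qquad\text{for }(j,a)\in\cT_k .
\end{equation}
Put $k'=\max(k-\ell,k_0)$. By \eqref{sup} and the Lipschitz property of $1/K_j$,
\begin{equation}\label{oldK}
K_j(\w_a)\le b_k\qquad\text{for }\w\in U_k,\ j\le k',\ a\in\Z .
\end{equation}
Below, $\alpha^*$ denotes a point of $\cG$ nearest to $\alpha$.

\begin{lem}\label{pieces}
Let $\w\in U_j$ and $K=K_j(\w)$, and use the norm $|\cdot|_{j,\w}$.
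\begin{enumerate}
\item For real $x'$ with $|x'-x|\le1/(2K)$, the point $(x',\alpha)$ is $(j,\delta_j)$-balanced with constant $C$.
\item The functions $\Pi_j$, $\Pi_j'$ and $\w'\mapsto\theta_j(\w'_l)$, $0\le l<T_j$, are holomorphic on $D_j(\w,1/K)$. There $\Pi_j$ and $\Pi_j'$ are $1+O(\Lambda\delta_j)$, and $|\theta_j(\w_l')|\le C\Lambda^2\delta_j^2/T_j$.
\item At the points $(x',\alpha)$ with $x'$ complex and $|x'-x|\le c/K$, $\Pi_j$ and $\Pi_j'$ are $1+O(\sqrt\Lambda\,\delta_j)$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $T_j|\alpha-\alpha^*|\le1/(\Lambda K)$. So the $Q_I$ move by at most $2\delta_jT_j$ between $(x',\alpha^*)$ and $(x',\alpha)$, and (1) follows from the stability property. The same property gives \eqref{slow} on $D_j(\w,1/K)$ with $\delta=2\Lambda\delta_j$. This implies (2), since the quadrilateral of $\theta_j(\w'_l)$ splits into two triangles, each with one side $O(\Lambda\delta_j/T_j)$ and the others $O(\Lambda\delta_j)$. By (1), $\Pi_j$ and $\Pi'_j$ are $1+O(\delta_j)$ for real $x'$. Item (3) follows from this and (2) by the two constants theorem, applied in each variable.
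\end{proof}

The next lemma says that the old part of the angle no longer grows.

\begin{lem}\label{old}
Let $\w\in U_j$. Then $\Psi_j^{\rm old}(\cdot,\alpha)$ is holomorphic on the strip of width $1/b_j$. There its first derivatives are at most $b_j$ and its second derivatives are at most $b_j^2$.
\end{lem}

\begin{proof}
Let $i\le j-\ell$ and $h=e^{-n/2}T_i^{-1/2}$. By \eqref{sup} and Lemma \ref{pieces}(2), $|\theta_i|\le1/T_i$ for $|\Im x|<h$ and $|\alpha'-\alpha^*|<h/T_i$. Lemma \ref{coh} gives $\theta_i(x,\alpha^*)=\bar\theta+u(x+\alpha^*)-u(x)$, with $\bar\theta$ constant and
\[
\|u\|_{h/2}\le C\psi(2/h)/T_i\le Cn^4e^n .
\]
On the strip of width $h/4$ we deduce
\[
\theta_i(x,\alpha)=\bar\theta+u(x+\alpha)-u(x)+O\big(n^4e^n|\alpha-\alpha^*|/h\big).
\]
Since $T_j|\alpha-\alpha^*|\le1/b_j\le h/8$, the Birkhoff sum of length $T_j$ of $\theta_i$ is $T_j\bar\theta+O(n^4e^n)$ there. Its derivatives of order $m=1,2$ on the strip of width $h/8$ are then $O(n^4e^nh^{-m})$. Sum over $i$, using $T_i\le2^{-20n}T_j$. The same argument bounds the contribution of $\phi_{k_0}$ independently of $n$.
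\end{proof}

\subsection{A pointwise bound}
Let $k>k_0$ and $\w\in U_k$, and write $\sigma_j=\sigma(j,k)$. A \emph{block of level $j$} is an interval $I=[a,a')\subset[-4T_k,4T_k]$ with $a\in T_j\Z$, $a'=a+T_j$ and $k'\le j<k$. By \eqref{nest}, the two previous lemmas apply at every level $i<k$ and every point $\w_l$ with $l\in T_i\Z$ and $|l|\le4T_k$.

Let $J_I=J_{j,a}(\w)$ and let $|\cdot|_I$ be the norm given by its frames. Define
\[
\cA_I(s)=A_{a'}(\w)^{-1}A_{T_j}(x+a\alpha+s,\alpha)A_a(\w),\qquad\Xi_I=\partial_s\cA_I(0),
\]
for $s\in\C^2$. The derivative $\Xi_I$ is additive in $I$. Put
\begin{align*}
\se_I&=b_j+\sqrt\Lambda\sum_{i\le j}\delta_i\big(K_i(\w_a)+K_i(\w_{a'})\big),\qquad\sg_I=\se_I+|\partial_x\Psi_j(\w_a)|,\\
\sr_I&=\sqrt\Lambda\sum_{i\le j}\delta_i\big(K_i(\w_a)^2+K_i(\w_{a'})^2\big)+\Lambda^2\sum_{j-\ell<i<j}\delta_i^2\sum_{l\in T_i\Z\cap I}K_i(\w_l)^2 .
\end{align*}

\begin{lem}\label{block}
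We have $|\Xi_I|_I\le C\sg_I$ and $|[\Xi_I,J_I]|_I\le C(\se_I+\delta_j\sg_I)$. If $I$ has level $k'$, $|s|\le c/b_k$ and $|s|^2(\sg_I^2+\sr_I)\le1$, then
\[
|\cA_I(s)-1-s\cdot\Xi_I|_I\le C|s|^2(\sg_I^2+\sr_I).
\]
\end{lem}

\begin{proof}
After conjugating by $A_a(\w)$ we may take $a=0$. Let $\w'=(x+s,\alpha)$ and $\beta_i(\w)=B_i(\w)^{-1}B_i(\w')$. Then
\begin{equation}\label{beta}
\beta_{i+1}(\w)=\big[B_i(\w)^{-1}\Pi_i(\w)^{-1}\Pi_i(\w')B_i(\w)\big]\,\beta_i(\w).
\end{equation}
Let $\tilde B=\Pi'_j(\w)B_j(\w)$, so that $\tilde B=B_j(\w)(1+O(\delta_j))$. By \eqref{fact},
\[
\cA_I(s)=\tilde B\,R_{-\Psi_j(\w)}\beta_j(\w_{T_j})R_{\Psi_j(\w)}\cdot R_{\Psi_j(\w')-\Psi_j(\w)}\cdot\beta_j(\w)^{-1}\tilde B^{-1}\cdot\Pi_j'(\w)\Pi_j'(\w')^{-1}.
\]
Thus $\cA_I(s)$ is a product of factors which equal $1$ at $s=0$. By Lemma \ref{pieces}(3) and Cauchy's estimate, a factor coming from $\Pi_i$ or $\Pi_i'$ has derivatives of order $m=1,2$ bounded by $C\sqrt\Lambda\,\delta_iK_i^m$. Those of $\beta_{k_0}$ are bounded by $b_j$. The first derivatives of all these factors add up to at most $C\se_I$.

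The remaining factor has first derivative $\partial_x\Psi_j\,\tilde BJ\tilde B^{-1}=\partial_x\Psi_j\,(J_I+O(\delta_j))$. This proves the first two bounds.

At level $k'$, \eqref{oldK} shows that $s$ lies in all the polydiscs used. By \eqref{split} and Lemmas \ref{pieces}(2) and \ref{old}, the second derivatives of $\Psi_j$ are at most $C(b_j^2+\sr_I)$ there. Expanding the product gives the last bound.
\end{proof}

Let $\mathsf E_j^2$ and $\mathsf G_j^2$ be the sums of $\se_I^2$ and $\sg_I^2$ over the blocks of level $j$. Let $\mathsf R$ be the sum of $\sr_I$ over the blocks of level $k'$.

\begin{lem}\label{point}
For $\w\in U_k$ we have $K_k(\w)\le C\mathsf K$, where
\[
\mathsf K^2=\frac1{\Lambda\delta_k}\Big(\sum_{j=k'}^{k-1}e^{\Lambda\sigma_j}\mathsf G_j^2+e^{\Lambda\sigma_{k'}}\mathsf R\Big)+\frac1{(\Lambda\delta_k)^2}\sum_{j=k'}^{k-1}2^{-(k-j)/4}\mathsf E_j^2+\frac{e^{\Lambda\gamma n}b_k^2}{\delta_k^2}.
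\]
\end{lem}

\begin{proof}
Let $\varepsilon$ be small depending on $M$, and let $\w'=\w+(s,s')$ with $\varrho=d_k(\w,\w')\le\varepsilon/\mathsf K$. Write $|\cdot|=|\cdot|_{k,\w}$. We shall prove that
\begin{equation}\label{goal}
|A_l(\w)^{-1}A_l(\w')-1|\le C\varepsilon,\qquad|Q_{\tilde I}(\w')-Q_{\tilde I}(\w)|\le C\varepsilon\Lambda\delta_kT_k
\end{equation}
for $|l|\le4T_k$ and all intervals $\tilde I\subset[-4T_k,4T_k]$. This suffices, because the second bound also shows that the norms at the real points of the polydisc are comparable.

By \eqref{slow}, for a block $I$ of level $j$ the norms $|\cdot|$ and $|\cdot|_I$ agree up to a factor $Ce^{C\sigma_j}$. For any $a\le a'$ let
\[
\cA_{[a,a')}=A_{a'}(\w)^{-1}A_{a'-a}(\w_a')A_a(\w).
\]
These matrices are multiplicative under concatenation. If $[a,a')$ is part of a block of level $k'$, then by \eqref{oldK} and the Schwarz lemma
\begin{equation}\label{part}
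|\cA_{[a,a')}-1|\le Ce^{C\gamma n}\varrho\,b_k\le C\varepsilon\delta_k .
\end{equation}

\emph{Linear parts.} For a block $I=[a,a')$ of level $k'$ let $X_I=(s+as')\cdot\Xi_I$, and extend $X_I$ additively to all blocks. For any block $I=[a,a')$ we then have
\[
X_I=(s+as')\cdot\Xi_I+\sum_{I'}|I'|\,s'\cdot\Xi_{I'},
\]
where $I'$ runs over the blocks strictly inside $I$ which are right halves of their parents. So $X_I$ is a combination of the $\Xi_{I'}$, $I'\subset I$, with coefficients at most $5\varrho|I'|/|I|$. Let $x_j^2$ be the sum of $|X_I|^2$ over the blocks of level $j$. Lemma \ref{block} and Cauchy--Schwarz give
\[
x_j\le C\varrho\sum_{i\le j}2^{(i-j)/2}e^{C\sigma_i}\mathsf G_i .
\]
Hence, by the definition of $\mathsf K$ and \eqref{prof2},
\begin{equation}\label{xj}
\sum_jx_j^2\le C\varepsilon^2\Lambda\delta_k,\qquad\sum_jx_j\le C\varepsilon\sqrt{\Lambda\delta_k}\Big(\sum_je^{-\Lambda\sigma_j/2}\Big)^{1/2}\le C\varepsilon .
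\end{equation}

\emph{Remainders.} Let $\cR_I=\cA_I-1-X_I$. At level $k'$, $\cA_I$ differs from $\cA_I(s+as')$ only by a displacement of $\alpha$, whose $d_{k'}$-size is at most $2^{k'-k}\varrho$. By Lemma \ref{block}, \eqref{oldK} and the Schwarz lemma,
\[
|\cR_I|_I\le C\varrho^2(\sg_I^2+\sr_I)+C2^{k'-k}\varrho\,b_k .
\]
Let $\tau$ be the sum of $|\cR_I|$ over the blocks of level $k'$, plus $\sum_jx_j^2$. Then $\tau\le C\varepsilon\Lambda\delta_k$.

If $I$ has halves $I'$, $I''$ of level $j$, then $\cR_I=\cR_{I'}+\cR_{I''}+(X_{I''}+\cR_{I''})(X_{I'}+\cR_{I'})$. For $\lambda_I=\log(1+|\cR_I|)$ this gives
\[
\lambda_I\le(1+x_j)(\lambda_{I'}+\lambda_{I''})+|X_{I'}||X_{I''}| .
\]
By induction and \eqref{xj}, $\lambda_I$ is at most $C$ times the part of $\tau$ which comes from blocks inside $I$. Hence $\sum|\cR_I|\le C\tau$ over any family of disjoint blocks.

We treat $l\ge0$; negative $l$ are symmetric. Write $[0,l)$ as a union of consecutive intervals: at most $8$ blocks of level $k-1$, then at most one block of each lower level, then a part of a block of level $k'$. Multiplying, and using \eqref{part} and \eqref{xj}, we get $|\cA_{[0,l)}-1|\le C\varepsilon$. This is the first half of \eqref{goal}.

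\emph{The sums $Q_{\tilde I}$.} We may assume $\tilde I\subset[0,4T_k]$. We have $N_l(\w')=\cA_{[0,l)}^{-1}N_l(\w)\cA_{[0,l)}$. Telescope along the above decomposition of $[0,l)$ and sum over $l\in\tilde I$. By positivity of the $q_l$ we have $\sum_l|N_l|\le CT_k$, so the partial blocks contribute at most $C\varepsilon\delta_kT_k$. The remaining terms are
\[
\sum_{I=[a,a')}\cA_{[0,a)}^{-1}\big(\cA_I^{-1}Q_{I^+}\cA_I-Q_{I^+}\big)\cA_{[0,a)} .
\]
Here $I^+$ is the set of $l\in\tilde I$ whose decomposition contains the block $I$. It is an interval lying within distance $8|I|$ of $I$. The term indexed by $I$ is at most $C|[X_I,Q_{I^+}]|+C|\cR_I||Q_{I^+}|$. The second parts add up to at most $C\tau\sum_je^{C\sigma_j}T_j\le C\tau T_k$.

Let $I$ have level $j$ and let $I'\subset I$ have level $i$. In the norm $|\cdot|_I$, $Q_{I^+}$ is $O(\delta_jT_j)$-close to a multiple of $J_I$. By \eqref{slow} and \eqref{prof1}, $|J_I-J_{I'}|\le C(k-i)e^{C\sigma_i}\delta_k$. Since $\sigma_i\le\gamma(k-i)$, Lemma \ref{block} gives
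\[
|[\Xi_{I'},Q_{I^+}]|\le C2^{(k-i)/20}\,T_j\,(\se_{I'}+\delta_k\sg_{I'}).
\]
There are $8\cdot2^{k-i}$ blocks of level $i$, and each lies in $k-i$ blocks $I$. By Cauchy--Schwarz,
\[
\sum_I|[X_I,Q_{I^+}]|\le C\varrho\,T_k\sum_i2^{-(k-i)/4}(\mathsf E_i+\delta_k\mathsf G_i)\le C\varepsilon\Lambda\delta_kT_k .
\]
This proves \eqref{goal}.
\end{proof}

\subsection{Proof of Proposition \ref{mean}}
Let
\[
\cN_j=\frac1{T_j}\int_{U_j}K_j^2\,d\w,\qquad\cM_j=\exp\Big(\sqrt\gamma\,n+\Lambda_1\sigma(0,j)-\frac j\ell\Big).
\]
We prove $\cN_k\le\cM_k$ by induction on $k$. This suffices, since $\Lambda_1\gamma\le\sqrt\gamma$. Because $j/\ell\le5n$, we have
\begin{equation}\label{floor}
b_j^2\le Ce^{2\gamma n-j/\ell}\,T_j\le e^{-\sqrt\gamma\,n/2}\,T_j\cM_j .
\end{equation}
This settles the case $k=k_0$. As $\delta_j\ge cn^{-2}$, it also makes all terms containing some $b_j$ negligible in what follows.

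Assume $\cN_i\le\cM_i$ for $i<k$. Note that $\cM_i=\cM_j\,e^{-\Lambda_1\sigma(i,j)+(j-i)/\ell}$ for $i\le j$. Let $I$ be a block of level $j$. The maps $\w\mapsto\w_a$ preserve Lebesgue measure. So \eqref{nest}, \eqref{prof1} and \eqref{prof2} give, for $\Lambda_1\ge\Lambda^2$,
\begin{equation}\label{er}
\int_{U_k}\se_I^2\le C\Lambda\delta_j^2T_j\cM_j,\qquad\int_{U_k}\sr_I\le C\sqrt\Lambda\,\delta_jT_j\cM_j .
\end{equation}
Indeed, the sums over $i\le j$ are geometric, and the last sum in $\sr_I$ has integral at most $\Lambda^2T_j\sum_{j-\ell<i<j}\delta_i^2\cM_i\le C\Lambda^2\Lambda_1^{-1}\delta_jT_j\cM_j$.

It remains to estimate $\partial_x\Psi_j$. Let $w_i=\chi(t_i)$, where $\chi$ is $1$ on $[0,\frac12]$, $0$ on $[1,\infty)$, and linear in between. Write $\nabla=(\partial_x,T_i^{-1}\partial_\alpha)$. Since $1/K_i^*$ is $9$-Lipschitz for $d_i$, we have $|\nabla w_i|\le C\Lambda K_i^*$ where $\frac12<t_i<1$, and $\nabla w_i=0$ almost everywhere else. Distinguish the term which realizes the maximum in $K_i^*$, and use \eqref{nest} and \eqref{oldK}. We get
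\[
\int|\nabla w_i|^2\le C_\Lambda\Big(b_i^2+T_i\sum_{i-\ell<r\le i}\cN_{r,i}\Big).
\]
Here $T_r\cN_{r,i}$ is the integral of $K_r^2$ over the part of $U_r$ where $\frac12<\Lambda T_i\dist(\alpha,\cG)K_r<1$. For fixed $r$ these sets are disjoint, so $\sum_i\cN_{r,i}\le\cN_r$.

On $U_i$, Lemma \ref{pieces}(2) gives $|\Theta_i|\le C_\Lambda\delta_i^2$ and $|\nabla\Theta_i|\le C_\Lambda\delta_i^2K_i$. Therefore
\[
\int|\nabla(w_i\Theta_i)|^2\le C_\Lambda\delta_i^4T_i\tilde\cM_i,\qquad\text{where}\quad\tilde\cM_i=\cM_i+\sum_{i-\ell<r\le i}\cN_{r,i}.
\]
If $\w\in U_j$, then $w_i(\w_a)=1$ at all the points which occur in \eqref{split}, by \eqref{nest}. So almost everywhere on $U_j$ we may replace $\partial_x\Theta_i$ by $\partial_x(w_i\Theta_i)$. Lemma \ref{old}, and Lemma \ref{aver} with $T=T_i$ and $N=T_j/T_i$, now give
\[
\|\partial_x\Psi_j\|_{L^2(U_j)}\le Cb_j+C_\Lambda T_j^{1/2}\sum_{j-\ell<i<j}\delta_i^2\tilde\cM_i^{1/2}.
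\]
By Cauchy--Schwarz and \eqref{prof2}, the square of the last sum is at most
\[
\sum_{i<j}\delta_i^4e^{-\Lambda_1\sigma(i,j)/2}\ \cdot\ 2\!\!\sum_{j-2\ell<r<j}\!\!e^{\Lambda_1\sigma(r,j)/2}\cM_r\ \le\ \frac{C\delta_j^3}{\Lambda_1}\cdot\frac{C\cM_j}{\Lambda_1\delta_j}.
\]
For $\Lambda_1$ large in terms of $\Lambda$, this and \eqref{er} yield $\int_{U_k}\sg_I^2\le C\Lambda\delta_j^2T_j\cM_j$.

Integrate Lemma \ref{point} over $U_k$. There are $8T_k/T_j$ blocks of level $j$, and $k-j\le\ell$. The terms in $\mathsf G_j$, $\mathsf R$, $\mathsf E_j$ and $b_k$ give, in this order,
\[
\frac{\cN_k}{\cM_k}\le C\delta_k\sum_{j<k}e^{-\Lambda_1\sigma_j/2}+\frac C{\sqrt\Lambda}+\frac C\Lambda+Cn^4e^{(\Lambda\gamma-\sqrt\gamma/2)n}.
\]
The first term is at most $C/\Lambda_1$ by \eqref{prof2}. With our choice of constants the right side is at most $1$. \qed

\section{Proof of Theorem \ref{main}}

We keep the conventions of Section \ref{induct}. The first lemma turns the mean bound back into the uniform bounds that were assumed in proving it.

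\begin{lem}\label{back}
Let $\alpha\in\DC(M)$ be such that $(E,\alpha)$ follows the profile. Assume that for all $k_0\le j<k$
\begin{equation}\label{hyp}
\int K_j(x,\alpha)^2\,dx\le T_j\,e^{3\sqrt\gamma\,n-j/\ell}.
\end{equation}
Then $\alpha$ is $k$-good. If $k\ge k_1-\ell$, then $K_k(x,\alpha)\le e^{-2n}T_k^{1/2}$ for all $x$.
\end{lem}

\begin{proof}
We use induction on $k$, and first bound $K_k$. For $k=k_0$, \eqref{sup} is clear. Let $k>k_0$, so that $\alpha$ is $(k-1)$-good. By \eqref{slow} and \eqref{prof1}, all the norms of level at most $k$ are within a factor $e^{C\gamma n}$ of the Euclidean one, and $\|A_l\|\le e^{C\gamma n}$ for $|l|\le8T_k$.

Let $j<k$. Cut $[-4T_k,4T_k)$ into intervals $I$ of length $T_j$, and put $\kappa_I=\min_{l\in I}K_j(\w_l)$. Let $\w'\in D_k(\w,\varrho)$. Apply Definition \ref{defK} and the Schwarz lemma at the point where the minimum is attained. It shows that the product of the matrices over any part of $I$ changes by a factor $1+O(e^{C\gamma n}\varrho\kappa_I)$. Multiplying these factors, and using $\delta_k\ge cn^{-2}$, we get
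\begin{equation}\label{crude}
K_k(\w)\le e^{C\gamma n}\sum_I\kappa_I .
\end{equation}
Since $1/K_j$ is Lipschitz, $\min(K_j(\w_l)^2/T_k,1)$ is at most $C$ times the integral of $K_j^2$ over the square of side $T_k^{-1/2}$ centered at $x+l\alpha$. By \eqref{disc}, no point lies in more than $Cn^8$ of these squares. So \eqref{hyp} gives
\begin{equation}\label{pack}
\sum_I\min(\kappa_I^2/T_k,1)\le e^{4\sqrt\gamma\,n-j/\ell}.
\end{equation}

Let $m=\lfloor n/2\rfloor$. If $k-k_0\le m$, then \eqref{crude} with $j=k_0$ gives $K_k\le e^{C\gamma n}2^m\le e^{n/2}$. Otherwise take $j=k-m$. By \eqref{pack}, at most $e^{4\sqrt\gamma n}$ of the $\kappa_I$ exceed $T_k^{1/2}$, and these satisfy \eqref{sup}. Hence
\[
K_k\le e^{C\gamma n}\big(2^m+e^{4\sqrt\gamma\,n}\,2^{-m/2}e^{n/2}\big)T_k^{1/2}\le e^{n/2}T_k^{1/2}.
\]
If $k\ge k_1-\ell$, take $j=k-1$ instead. The right side of \eqref{pack} is then at most $e^{4\sqrt\gamma n-5n+2}$, and \eqref{crude} gives $K_k\le e^{-2n}T_k^{1/2}$.

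It remains to see that every point is $(k,\delta_k)$-balanced. Since $(E,\alpha)$ follows the profile, this holds with constant $C_0$ along an orbit segment of length $2^{2\ell}T_k$. By \eqref{disc}, the segment comes within distance $Cn^42^{-\ell}T_k^{-1/2}$ of every $x$. By \eqref{sup}, this is less than $1/(\Lambda\sup K_k)$. So the $Q_I$ move by at most $2\delta_kT_k$ from the nearest point of the segment to $x$, and the stability property applies.
\end{proof}

\begin{lem}\label{end}
Suppose that the hypotheses of Lemma \ref{back} hold with $k=k_1$, and that $\rho(\alpha,S_{v,E})\in\DC_\alpha(M)$. Then $(\alpha,S_{v,E})$ is conjugate to a constant rotation by an analytic map homotopic to a constant.
\end{lem}

\begin{proof}
Let $k=k_1$, $T=T_k$ and $h=e^nT^{-1/2}$. By Lemma \ref{back}, $K_i\le e^{-2n}T_i^{1/2}$ for $i\ge k-\ell$, and $K_i\le e^{-2n}T^{1/2}$ for all $i$. Apply Lemma \ref{pieces} with $\cG=\{\alpha\}$. By \eqref{beta}, $B_k(\cdot,\alpha)$ is holomorphic on the strip of width $h$, and $\|B_k\|_h\le e^{C_\Lambda\gamma n}$. By the stability property, $\|\Pi(J_{k,1},J_{k,0})-1\|_h\le e^{C_\Lambda\gamma n}/T$.

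Write $\phi_k=\bar\phi+u(\cdot+\alpha)-u$ with $\bar\phi$ constant, by applying Lemma \ref{coh} to $\phi_{k_0}$ and to each $\theta_i$. As in the proof of Lemma \ref{old}, $\phi_{k_0}$ and the levels $i\le k-\ell$ contribute at most $b_k$ to $\|\partial_xu\|_h$. For $i>k-\ell$, $\theta_i$ is bounded by $1/T_i$ on the strip of width $e^{2n}T_i^{-1/2}$, and contributes at most $Cn^4e^{-6n}T_i^{1/2}$. Thus $|\Im u|\le1$ on the strip of width $h$.

Let $B=B_kR_u$. By \eqref{one},
\[
\|B(\cdot+\alpha)^{-1}S_{v,E}\,B-R_{\bar\phi}\|_h\le e^{C_\Lambda\gamma n}/T .
\]
Since $\psi(1/h)\le Cn^4e^{-2n}T$, Lemma \ref{kam} applies.
\end{proof}

We now prove the theorem. Let $\mathcal B_M$ be the set of pairs $(E,\alpha)$ with
\[
\alpha\in\DC(M),\qquad E\in Z_M,\qquad\rho(\alpha,S_{v,E})\in\DC_\alpha(M),
\]
for which the conclusion of Lemma \ref{end} fails. It is measurable: by Montel's theorem, that conclusion holds on a countable union of compact sets. By Section \ref{prelim}, Proposition \ref{kotani}(1) and Fubini's theorem, it is enough to show that $|\mathcal B_M|=0$ for every $M$.

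Fix $E$ and a profile. Consider the $\alpha$ such that $(E,\alpha)$ belongs to $\mathcal B_M$ and follows this profile. By Lemma \ref{end}, for each of them there is a first level $k<k_1$ at which \eqref{hyp} fails. By Lemma \ref{back}, $\alpha$ is then $k$-good. For a given $k$, apply Proposition \ref{mean} to the compact sets of such $\alpha$. Markov's inequality shows that they have measure at most $e^{-\sqrt\gamma n}$.

Summing over $k$ and over the profiles, and integrating in $E$, we obtain
\[
|\mathcal B_M|\le(4+2\sup|v|)\,k_1\,3^{\gamma n}e^{-\sqrt\gamma\,n}+\int_{\DC(M)}|Z_M\smallsetminus Z_M(k_0,n)|\,d\alpha .
\]
Let $n\to\infty$ and then $k_0\to\infty$. The first term tends to $0$ because $\gamma$ is small. The second tends to $0$ by Proposition \ref{kotani}(2), since the integrand is bounded. \qed

\end{document}
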